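# The inviscid limit for analytic vortex sheets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible Navier–Stokes flow issued from an analytic vortex sheet, in two, three or more dimensions, is smooth on a time interval independent of the viscosity $\nu$. As $\nu\to0$ it converges to a vortex sheet solution of the Euler equations. For irrotational outer flow, the limit is the Birkhoff–Rott solution. No smallness, symmetry, sign or graph condition is needed, and the data need not be prepared. We obtain the sharp rate of convergence and a pointwise estimate uniform in viscosity and initial thickness. We also justify the Prandtl equations for the viscous layer at leading order.

## 1. Introduction

Let $d\ge2$, and let $\Omega$ be $\mathbb R^d$, $\mathbb T^d$ or the cylinder $\mathbb T^{d-1}\times\mathbb R$. We consider
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla\pi=\nu\Delta u,\qquad \operatorname{div}u=0,\tag{1.1}$$
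with data whose tangential component jumps across a hypersurface. For $\nu>0$, "solution" means bounded mild solution. Such solutions are unique and are smooth for $t>0$ [GIM].

### Previous results

Yuan and Zhao [YZ] prove global stability of planar viscous vortex layers at fixed viscosity. They present this as a step towards the small viscosity limit, and recall Wu's question [W1] about the effect of viscosity on vortex sheets. The best results on that limit, to our knowledge, are the following.

* **Inviscid sheets.** Analytic sheets exist for a short time in two and three dimensions, by Sulem, Sulem, Bardos and Frisch [SSBF]. The problem is ill-posed in Sobolev spaces, and singularities can form [CO]. In two dimensions, sufficiently regular sheets of nonvanishing strength are automatically analytic [Le, W2].
* **Weak limits.** For planar vorticity of one sign, subsequences of viscous solutions converge to some weak Euler solution [De, Ma]. This does not identify the limit, and weak solutions with sheet data are not unique [Sz]. The limit has been identified for symmetric flows, such as plane-parallel ones [BTW].
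* **Thin inviscid layers.** Euler layers converge to Birkhoff–Rott sheets as their thickness vanishes. This is due to Benedetto–Pulvirenti [BP], Caflisch–Lombardo–Sammartino [CLS], and Enciso–Fernández–Meyer [EFM1, EFM2]. The last paper treats three dimensions.
* **Viscous layers.** Caflisch and Sammartino [CS] derived layer equations in two dimensions and solved them in an analytic class. The survey [MM] notes that their justification is lacking even for analytic data. Sueur [Su] gave a conditional, Kato-type criterion for convergence.

Whether analytic vortex sheets are limits of Navier–Stokes flows is stated as an open problem in [Su] and [EFM1]. The latter also raises the question of estimates uniform in both thickness and viscosity. We answer both questions.

### Results

An **analytic vortex sheet** is a real divergence-free field $u_0$, together with a compact real-analytic hypersurface $\Gamma_0$, such that:

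1. $\Omega\setminus\Gamma_0$ is the disjoint union of two open sets $\Omega_\pm$, each with boundary $\Gamma_0$.
2. Each $u_0|_{\Omega_\pm}$ extends to a bounded holomorphic function on the complex points within some fixed distance of $\Omega_\pm$.
3. On $\mathbb R^d$, the extensions are $O(|z|^{-\kappa})$ at infinity for some $\kappa>0$. On the cylinder, the flux of $u_0$ through a cross-section is zero, which a Galilean transformation always achieves.

This includes the Biot–Savart field of an analytic vorticity density on a closed analytic curve or surface. It also allows vorticity off the sheet.

**Theorem 1.** *For every analytic vortex sheet there are $T,C,c>0$ with the following properties.*

**(a)** *The Euler equations have a weak solution $u^0$ on $[0,T]$ with datum $u_0$, and an analytic hypersurface $\Gamma_t$ moving with the fluid, such that $u^0(t)$ is $C^2$ up to $\Gamma_t$ from each side and has analytic traces $u^0_\pm$. If $d\le3$ and $u_0$ is irrotational off $\Gamma_0$, this is the analytic Birkhoff–Rott solution.*

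**(b)** *For all $\nu\in(0,1]$ and $\delta\in[0,1]$, the solution $u^{\nu,\delta}$ of (1.1) with datum $e^{\delta^2\Delta}u_0$ exists on $[0,T]$. With $\epsilon=\sqrt{\nu t+\delta^2}$,*
$$|u^{\nu,\delta}-u^0|(t,x)\le C\epsilon+Ce^{-c\operatorname{dist}(x,\Gamma_t)/\epsilon}.\tag{1.2}$$

**(c)** *The solution $u^\nu=u^{\nu,0}$ issued from the sheet itself satisfies*
$$|\nabla u^\nu(t,x)|\le C+\frac C{\sqrt{\nu t}}\,e^{-c\operatorname{dist}(x,\Gamma_t)/\sqrt{\nu t}}.\tag{1.3}$$
*The image $\Gamma^\nu_t$ of $\Gamma_0$ under its flow lies within $C\sqrt{\nu t}$ of $\Gamma_t$. If $u_0$ is discontinuous, $1\le q<\infty$, and $K$ is a compact set containing the unit neighbourhood of $\Gamma_0$, then*
$$C_{K,q}^{-1}(\nu t)^{1/(2q)}\le\|u^\nu(t)-u^0(t)\|_{L^q(K)}\le C_{K,q}(\nu t)^{1/(2q)}.\tag{1.4}$$

If $u_0\in L^2$, weak–strong uniqueness shows that every Leray–Hopf solution equals $u^\nu$ on $[0,T]$. Moreover $u^\nu\to u^0$ in $L^\infty(0,T;L^2(\Omega))$. Indeed, the uniform $L^2\cap L^\infty$ bound and the local energy identity give $\int_{|x|>2R}|u^\nu|^2\le\int_{|x|>R}|u_0|^2+C/R$.

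Both $\Gamma_t$ and $\Gamma_t^\nu$ are normal graphs over $\Gamma_0$. Let $\gamma(t,a)$ and $\gamma^\nu(t,a)$, $a\in\Gamma_0$, be these parametrizations. Let $n,n^\nu$ be the unit normals pointing to the $+$ side. Greek indices refer to local coordinates on $\Gamma_0$.

**Theorem 2.** *After decreasing $T$, the limit*
$$V(t,a,Y)=\lim_{\nu\to0}u^\nu\big(t,\gamma^\nu(t,a)+\sqrt\nu\,Y\,n^\nu(t,a)\big)$$
*exists locally uniformly on $(0,T]\times\Gamma_0\times\mathbb R$. It has the form $V=\partial_t\gamma+V^\alpha\partial_\alpha\gamma$ and solves the Prandtl system*
$$\Big[\partial_tV+V^\alpha\partial_\alpha V-\Big(\int_0^Y\operatorname{div}_{\Gamma_t}V\,dY'\Big)\partial_YV-\partial_Y^2V+\nabla_{\Gamma_t}\pi^0\Big]_{\tan}=0,\tag{1.5}$$
$$|V-u^0_\pm\circ\gamma|\le Ce^{-c|Y|/\sqrt t}\qquad(\pm Y>0).\tag{1.6}$$
*Here $\pi^0$ is the Euler pressure, and $[\cdot]_{\tan}$ is the component tangent to $\Gamma_t$.*

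The results are local in time. We do not claim convergence up to the first singularity of the sheet, and we do not treat compressible fluids.

### Method

We use coordinates that follow the viscous flow in the direction normal to the sheet only. They stay uniformly bi-Lipschitz, and in them convection involves only derivatives tangent to $\Gamma_0$. The heat kernel in these coordinates is explicit. Its derivative with respect to the coordinates is bounded independently of $\nu$, so it serves as a uniform Levi parametrix. The whole system then loses one tangential derivative, and a Cauchy–Kovalevskaya iteration applies. No approximate solution is needed.

Several ingredients are borrowed: regularity along tangent vector fields [Ch, MR], material foliations [EFM1], the parameter trick for analyticity [An], an impulse variable [Os], and the Nirenberg–Nishida iteration [Ni].

## 2. Function spaces

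Functions on $\Omega$ are identified with their lifts to $\mathbb R^d$. Constants do not depend on $\nu,\delta,\epsilon$, or on the radii $\sigma,\eta$ below. Fix $p\in(d,\infty)$, with $p\kappa>d$ if $\Omega=\mathbb R^d$. **On the cylinder, $L^p$ and $W^{k,p}$ denote the uniformly local spaces.**

The operators $R_{ij}=\partial_i\partial_j\Delta^{-1}$ are bounded on $L^p$. On $\mathbb T^d$ they annihilate constants. On the cylinder they multiply the horizontal mean by $\delta_{id}\delta_{jd}$, and act on the remainder by an exponentially decaying Calderón–Zygmund kernel.

Put $\mathbb Q=(R_{ij})$ and $\mathbb P=I-\mathbb Q$. The range of $\mathbb Q$ consists of the gradients in $L^p$. Its kernel consists of the *solenoidal* fields, meaning divergence-free and, on the cylinder, of zero flux.

### Tangent vector fields

Call a function *regular* if it has a bounded holomorphic extension to a strip $|\operatorname{Im}z|<r_0$. Write $\mathsf d=\operatorname{dist}(\cdot,\Gamma_0)$. There is a real regular function $\rho$ such that, with $N=\nabla\rho$,
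$$\Omega_\pm=\{\pm\rho>0\},\qquad|\rho|\ge c\min(\mathsf d,1),\qquad\Lambda:=|N|^2+\rho^2\ge c.$$

To construct it, recall that the additive Cousin problem is solvable for real-analytic functions [Ca]. Thus $\log\mathsf d=g_1-g_2$ near $\Gamma_0$, with $g_1$ analytic on $\Omega\setminus\Gamma_0$ and $g_2$ analytic across $\Gamma_0$. The function equal to $\pm e^{g_1}$ on $\Omega_\pm$ is then an analytic defining function. On $\mathbb T^d$ this is $\rho$. In the other cases, apply $\tanh$ to each nonperiodic coordinate, perform this construction for the image of $\Gamma_0$, and pull the result back.

The letter $Z$ denotes any of the fields
$$Z_{ij}=N_i\partial_j-N_j\partial_i,\qquad Z_i=\rho\,\partial_i,$$
and $Z^I$ denotes a product of $|I|$ of them. They are tangent to $\Gamma_0$, so $Z\mathbf 1_{\Omega_\pm}=0$. For any vector field $F$,
$$\Lambda\,F\cdot\nabla=\sum_{i,j}N_iF_jZ_{ij}+\rho\sum_jF_jZ_j+(N\cdot F)\,N\cdot\nabla,\tag{2.1}$$
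$$\partial_j(N\cdot F)=\partial_jN\cdot F+\sum_iZ_{ij}F_i+N_j\operatorname{div}F.\tag{2.2}$$
If $N\cdot F=\rho^2g$, the last term of (2.1) equals $\rho g\sum_jN_jZ_j$.

Near $\Gamma_0$ we use the analytic coordinates $(a,\rho)$, where $a$ is the nearest point of $\Gamma_0$. There the fields $Z$ and the fields $\partial_\alpha,\rho\partial_\rho$ are analytic linear combinations of each other.

### Base spaces

For $0<\epsilon\le2$, define
$$\|f\|_{\mathcal B}=\|f\|_\infty+\|f\|_p+\sum_Z\|Zf\|_p,\qquad\|f\|_{\mathcal S}=\sum_\pm\|f\|_{W^{3,p}(\Omega_\pm)},$$
$$\|f\|_{\mathcal M}=\sum_{|I|\le2}\|Z^If\|_\infty,\qquad\|f\|_{\mathcal L_\epsilon}=\sum_{|I|\le2}\|e^{\mathsf d/\epsilon}Z^If\|_\infty,$$
$$\|f\|_{\mathcal W_\epsilon}=\inf\big\{\|f_1\|_{\mathcal L_\epsilon}+\epsilon^{-1}\|f_2\|_{\mathcal B}:\ f=f_1+f_2\big\}.$$
We will solve Navier–Stokes in $\mathcal B$, solve Euler in $\mathcal S$, and bound the difference in $\mathcal W_\epsilon$.

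The spaces $\mathcal B,\mathcal S,\mathcal M$ are Banach algebras, the Leibniz rule being justified by Friedrichs mollification. Both $W^{1,p}$ and $\mathcal S$ embed in $\mathcal B$. Elements of $\mathcal M$ multiply $\mathcal B$, $\mathcal L_\epsilon$ and $\mathcal W_\epsilon$ boundedly. Also
$$c\|f\|_{\mathcal B}\le\|f\|_{\mathcal W_\epsilon}\le\epsilon^{-1}\|f\|_{\mathcal B},\qquad|f|\le\|f\|_{\mathcal W_\epsilon}\big(\epsilon+e^{-\mathsf d/\epsilon}\big).\tag{2.3}$$

### Analytic scales

For any finite sequence of fields $Z^{(1)},\dots,Z^{(n)}$ and $s\in\mathbb C^n$, put
$$\phi_s=e^{s_1Z^{(1)}}\circ\dots\circ e^{s_nZ^{(n)}},\qquad|s|=\sum_k|s_k|.$$
On a complex strip, the $k$th flow moves points by at most $C|s_k|$. Hence there is $\sigma_0\in(0,1]$, independent of the sequence, such that $\phi_s(z)$ is holomorphic for $|s|<\sigma_0$ and $z$ in a smaller strip. Cauchy's inequalities give
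$$\|\phi_s-\mathrm{id}\|_{C^k(\mathbb R^d)}\le C_k|s|.\tag{2.4}$$
For real $s$, the map $\phi_s$ is a diffeomorphism preserving $\Omega_\pm$. We will decrease $\sigma_0$ finitely many times.

Let $\mathcal E$ be $L^\infty$ or one of the base spaces, and let $\sigma\le\sigma_0$. We say that $f\in\mathcal E_\sigma$ if, for every sequence, the map $s\mapsto f\circ\phi_s$ extends from real $s$ to a holomorphic $\mathcal E$-valued map $f_s$ on $\{|s|<\sigma\}$, and
$$\|f\|_{\mathcal E,\sigma}:=\sup_{\text{sequences}}\ \sup_{|s|<\sigma}\|f_s\|_{\mathcal E}<\infty.$$
This is a Banach space. Since $(fg)_s=f_sg_s$, all product estimates pass to these spaces. The finitely many regular coefficients used below are multipliers for small $\sigma_0$. By (2.4) and the hypotheses, $u_0\in\mathcal S_{\sigma_0}$.

Adding a field at the beginning of a sequence and differentiating in the new parameter produces $(Zf)_s$. Adding it at the end produces $Z(f_s)$. Cauchy's inequality therefore gives
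$$\|Zf\|_{\mathcal E,\sigma-\eta}\le\eta^{-1}\|f\|_{\mathcal E,\sigma},\qquad\|f\|_{\mathcal M,\sigma-\eta}\le C\eta^{-2}\|f\|_{L^\infty,\sigma}.\tag{2.5}$$

We use the following standard fact: a locally bounded Banach-valued map is holomorphic if its compositions with a separating family of continuous functionals are holomorphic [AN]. Once bounds are known, holomorphy can thus be checked against test functions.

## 3. The Leray projector

For $X=\mathrm{id}+\xi$, where $\xi$ is a bounded function on $\Omega$ with small Lipschitz constant, write
$$G=\nabla X=(\partial_jX_i),\qquad A=G^{-1},\qquad J=\det G,\qquad L=JAA^T-I.$$
Suppose $X$ is real. A field $F$ is a gradient exactly when $G^T(F\circ X)$ is one. By Piola's identity, $F$ is solenoidal exactly when $JA(F\circ X)$ is, and the columns of $JA$ are divergence-free.

Define $\mathbb Q_XF=(\mathbb Q(F\circ X^{-1}))\circ X$ and $\mathbb P_X=I-\mathbb Q_X$. Then $\Theta=G^T\mathbb Q_XF$ is a gradient and $JA(F-A^T\Theta)$ is solenoidal. Hence
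$$\Theta+\mathbb Q(L\Theta)=\mathbb Q(JAF),\qquad\mathbb Q_XF=A^T(I+\mathbb QL)^{-1}\mathbb Q(JAF).\tag{3.1}$$

**Lemma 3.** *For $\mathcal E=\mathcal B,\mathcal S,\mathcal W_\epsilon$, the operator $\mathbb Q$ is bounded on $\mathcal E$ and on $\mathcal E_\sigma$, uniformly in $\epsilon$ and $\sigma\le\sigma_0$.*

*Proof.* Let $\Pi=N\otimes N/\Lambda$, and put
$$F^\sharp=\mathbb QF-\Pi F=\mathbb Q(F-\Pi F)-\mathbb P\Pi F.$$
For any field $E$,
$$\partial_k(\mathbb QE)_i=R_{ik}\operatorname{div}E,\qquad\partial_k(\mathbb PE)_i=\sum_jR_{jk}(\partial_jE_i-\partial_iE_j).$$
Consequently
$$\partial_kF^\sharp_i=\sum_jR_{jk}h_{ij},\qquad h_{ij}=\delta_{ij}\operatorname{div}(F-\Pi F)-Z_{ij}\Big(\frac{N\cdot F}\Lambda\Big).\tag{3.2}$$
We have $N\cdot(F-\Pi F)=\rho^2(N\cdot F)/\Lambda$. By (2.1), each $h_{ij}$ is therefore a linear combination of components of $F$ and $ZF$, with regular coefficients.

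*The space $\mathcal B$.* By (3.2), $\|F^\sharp\|_{W^{1,p}}\le C\|F\|_{\mathcal B}$, and $W^{1,p}\subset\mathcal B$.

*The space $\mathcal S$.* If the $R_{jk}$ are bounded on piecewise $W^{l,p}$, then (3.2) shows that they are bounded on piecewise $W^{l+1,p}$. Start from $l=0$.

*The space $\mathcal W_\epsilon$.* It suffices to prove $\|F^\sharp\|_{\mathcal B}\le C\epsilon$ when $\|F\|_{\mathcal L_\epsilon}\le1$. Cutting $F$ off to a fixed thin tube $\{|\rho|<r_1\}$ changes it by $O(\epsilon)$ in $\mathcal B$, so assume that $F$ is supported there.

Take $\chi\in C_c^\infty(-2r_1,2r_1)$ equal to $1$ on $[-r_1,r_1]$. Define vector fields
$$T_{ij}=g_{ij}\,\partial_\rho,\qquad g_{ij}=\chi(\rho)\int_0^\rho h_{ij}(a,\rho')\,d\rho'.$$
Since $|h_{ij}|+|Zh_{ij}|\le Ce^{-\mathsf d/\epsilon}$, the functions $g_{ij}$, $\partial_\alpha g_{ij}$ and $\rho\partial_\rho g_{ij}$ are $O(\epsilon)$. Thus
$$\|T_{ij}\|_{\mathcal B}+\|h_{ij}-\operatorname{div}T_{ij}\|_p\le C\epsilon.$$
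Set $E_i=\sum_j(\mathbb QT_{ij})_j$. Then $\|E\|_{\mathcal B}\le C\epsilon$, and (3.2) gives $\|\nabla(F^\sharp-E)\|_p\le C\epsilon$.

For a fixed mollifier $\vartheta$, we also have $\|\vartheta*F^\sharp\|_p\le C\|F\|_{L^1}\le C\epsilon$. The inequality $\|f\|_p\le\|\vartheta*f\|_p+C\|\nabla f\|_p$ now yields $\|F^\sharp-E\|_{W^{1,p}}\le C\epsilon$, as required.

*The analytic scales.* For real $s$, $(\mathbb QF)_s=\mathbb Q_{\phi_s}F_s$. By (2.4), the Neumann series in (3.1) converges in $\mathcal E$ uniformly for complex $|s|<\sigma_0$, if $\sigma_0$ is small. This gives the required extension. ∎

It follows from (3.1) that, for $\mathcal E=\mathcal B$ or $\mathcal S$ and small $\|\nabla\xi\|_{\mathcal E,\sigma}$, the operator $\mathbb P_X$ is bounded on $\mathcal E_\sigma$ and is a Lipschitz function of $\nabla\xi\in\mathcal E_\sigma$.

## 4. The heat kernel in Lipschitz coordinates

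For possibly complex $X$ with $\|\nabla\xi\|_\infty\le1/10$, and for $|\arg\tau|<1/10$, define
$$H_\tau[X]f(x)=\int_{\mathbb R^d}k(x,y)f(y)\,dy,\qquad k(x,y)=\frac{J(y)}{(4\pi\tau)^{d/2}}\exp\Big(-\frac{(X(x)-X(y))^2}{4\tau}\Big),$$
where $z^2=\sum z_j^2$. We have
$$|k(x,y)|\le C\mathsf G(x-y),\qquad\mathsf G(z)=|\tau|^{-d/2}e^{-c|z|^2/|\tau|}.$$
For real $X$, $H_\tau[X]f=(e^{\tau\Delta}(f\circ X^{-1}))\circ X$. Hence $H_\tau[X]1=1$, and this persists for complex $X$ near the identity by analytic continuation. Put
$$H'_\tau[X;b]=\frac d{dz}\Big|_{z=0}H_\tau[X+zb],\qquad H_0=I,\qquad H_0'=0.$$

**Lemma 4.** *There is $r>0$ such that the following holds whenever $\sigma\le\sigma_0$, $\xi,b,\nabla b\in\mathcal B_\sigma$, and $\|\nabla\xi\|_{\mathcal B,\sigma}\le r$.*

**(a)** *On $\mathcal B_\sigma$, the operators $H_\tau[X]$ and $H_\tau'[X;b]$ have norms at most $C$ and $C\|\nabla b\|_{\mathcal B,\sigma}$, uniformly in $\tau\ge0$. They are Lipschitz functions of $\nabla\xi\in\mathcal B_\sigma$, with the same respective bounds. They are norm continuous in $\tau>0$.*

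**(b)** *Suppose also that $\nabla\xi$ and $\nabla b$ are bounded in $\mathcal M_\sigma$, and that $0\le\tau\le\epsilon^2$. Then both $\mathcal K=H_\tau[X]-I$ and $\mathcal K=H'_\tau[X;b]$ satisfy*
$$\|\mathcal Kf\|_{\mathcal W_\epsilon,\sigma}\le C\|f\|_{\mathcal W_\epsilon,\sigma},\qquad\|\mathcal Kf\|_{\mathcal W_\epsilon,\sigma}\le C\|f\|_{\mathcal S,\sigma},$$
*with $C$ depending on those bounds.*

*Proof.* For real $s$, a change of variables gives
$$(H_\tau[X]f)_s=H_\tau[X_s]f_s,\qquad X_s=\phi_s+\xi_s,\qquad\nabla X_s=(I+(\nabla\xi)_s)\nabla\phi_s.$$
The analogous identity holds for $H'$, with $b_s$ in place of $b$. The right-hand sides make sense for complex $s$ and are holomorphic as distributions. It therefore suffices to prove uniform bounds in the base spaces for each fixed $s$. We drop the subscript $s$.

Let $\tilde Z=Z_x+Z_y+(\operatorname{div}Z)(y)$. Integration by parts gives
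$$Z\int kf\,dy=\int k\,Zf\,dy+\int(\tilde Zk)f\,dy.\tag{4.1}$$
The key point is that $(Z_x+Z_y)(X(x)-X(y))=ZX(x)-ZX(y)$ is again a difference.

(a) The function $\Upsilon=1+|\nabla(ZX)|+|ZJ|$ is bounded in $L^p+L^\infty$. Decreasing $c$ in $\mathsf G$, we have
$$|\tilde Zk(x,y)|\le C\mathsf G(x-y)\Big(\Upsilon(y)+\int_0^1\Upsilon(x+\theta(y-x))\,d\theta\Big).$$
Minkowski's inequality bounds the last term of (4.1) in $L^p$ by $C(\|f\|_\infty+\|f\|_p)$. Thus $H_\tau[X]$ is bounded on $\mathcal B$.

For small $r$, this argument applies to all complex $\xi$ with $\|\nabla\xi\|_{\mathcal B,\sigma}<2r$, and to all $|\arg\tau|<1/10$. The operator is holomorphic in $\tau$ and along complex lines in $\xi$. Cauchy's inequalities give the remaining assertions.

(b) Now $Z^IX$ and $Z^Ib$ are uniformly Lipschitz for $|I|\le2$. The kernel $k$ of either $H$ or $H'$ therefore satisfies
$$|\tilde Z^Ik|\le C\mathsf G(x-y),\qquad|I|\le2.$$
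By (4.1), $\mathcal K$ is bounded on $\mathcal B$. It is bounded on $\mathcal L_\epsilon$ because $e^{\mathsf d(x)/\epsilon}\le e^{\mathsf d(y)/\epsilon}e^{|x-y|/\sqrt\tau}$. This proves the first estimate.

For the second, write $f=\sum_\pm f_\pm\mathbf 1_{\Omega_\pm}$, with extensions $f_\pm\in W^{3,p}(\Omega)\subset\mathcal M$. Then
$$\mathcal K(f_\pm\mathbf 1_{\Omega_\pm})=\int_{\Omega_\pm}k(x,y)\big(f_\pm(y)-f_\pm(x)\big)\,dy+f_\pm\,\mathcal K\mathbf 1_{\Omega_\pm}.$$
By (4.1) and Minkowski's inequality, the integral has $\mathcal B$ norm at most $C\sqrt\tau\|f_\pm\|_{W^{2,p}}$.

For $x\in\Omega_\mp$ and $|I|\le2$,
$$|Z^I\mathcal K\mathbf 1_{\Omega_\pm}(x)|=\Big|\int_{\Omega_\pm}\tilde Z^Ik\,dy\Big|\le Ce^{-c\mathsf d(x)^2/\tau}\le Ce^{-\mathsf d(x)/\epsilon}.$$
The same bound holds on the other side, because $\mathcal K1=0$. Hence $\|f_\pm\mathcal K\mathbf 1_{\Omega_\pm}\|_{\mathcal L_\epsilon}\le C\|f\|_{\mathcal S}$. ∎

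## 5. Existence on a uniform time interval

In this section $\nu,\delta\in[0,1]$. By Lemma 4, the datum $u_{\rm in}=e^{\delta^2\Delta}u_0=H_{\delta^2}[\mathrm{id}]u_0$ is bounded in $\mathcal B_{\sigma_0}$.

### The moving coordinates

Given real $X=\mathrm{id}+\xi$ and a real field $w$, define
$$v=\mathbb P_Xw,\qquad D=N\cdot JAN+\rho^2,\qquad\beta=\frac{N\cdot JAv}D,\qquad b=\beta N,\qquad W=A(v-b).$$
Here $v$ will be the fluid velocity in the moving coordinates, and $b$ will be $\partial_tX$. The choice of $\beta$ gives
$$N\cdot W=\rho^2\beta/J.\tag{5.1}$$
Thus (2.1) expresses $W\cdot\nabla$ as a combination of the fields $Z$. This defines $W\cdot\nabla v$, even for discontinuous $v$. Put
$$\mathcal F=-W\cdot\nabla v-A^T(\nabla b)^T(w-v).$$

**Lemma 5.** *Each component of $b$, $\nabla b$, $W\cdot\nabla v$ and $\mathcal F$ is a finite sum of terms $\Phi\psi$. Here $\Phi$ is a polynomial in $\nabla\xi,v,w,1/J,1/D$ with regular coefficients, and $\psi$ is a component of $v$, $Zv$ or $Z\nabla\xi$.*

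*Proof.* For $b$ this is the definition. For $W\cdot\nabla v$ it follows from (2.1) and (5.1).

The fields $JAv$ and $JAe_k$ are divergence-free. By (2.2), the full gradients of $N\cdot JAv$ and $N\cdot JAe_k$ contain only $Z$ derivatives of $v$ and $\nabla\xi$, and are affine in these derivatives. Since $D=\sum_kN_k(N\cdot JAe_k)+\rho^2$, the quotient rule gives the assertion for $\nabla b$. The assertion for $\mathcal F$ follows. ∎

### The fixed point

The unknown is a pair $U=(g,f)$ of real time-dependent vector fields, measured by
$$|U|_\sigma=\|g\|_{\mathcal B,\sigma}+\|\nabla g\|_{\mathcal B,\sigma}+\|f\|_{\mathcal B,\sigma}.$$
Set $\xi(t)=\int_0^tg\,dt'$ and
$$w(t)=H_{\nu t}[X(t)]u_{\rm in}+\int_0^tH_{\nu(t-t')}[X(t)]f(t')\,dt'.\tag{5.2}$$
The coordinates in (5.2) are always taken at the final time $t$. Form $v,b,\mathcal F$ as above, and define
$$\mathcal R(t)=H'_{\nu t}[X(t);b(t)]u_{\rm in}+\int_0^tH'_{\nu(t-t')}[X(t);b(t)]f(t')\,dt',\tag{5.3}$$
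$$\mathcal TU=(b,\ \mathcal F-\mathcal R).$$

Call $U$ *admissible at $(\sigma,t)$* if it is bounded and continuous on $(0,t]$ for $|\cdot|_\sigma$, and $\int_0^t|U|_\sigma\,dt'\le r$. Decrease $r$ so that the Neumann series for $\mathbb P_X$, $1/J$ and $1/D$ converge.

By Lemmas 3 and 4(a), the functions $\nabla\xi,w,v$ are then bounded in $\mathcal B_\sigma$. They are Lipschitz functions of $U$ for the norm $\int_0^t|U|_\sigma\,dt'$. By Lemma 5 and (2.5), forming $b,\nabla b,\mathcal F$ costs one factor $\eta^{-1}$. The same holds for $\mathcal R$, by Lemma 4(a), since $\mathcal R$ is linear in $b$. Thus, for admissible $U$ and $\tilde U$,
$$|\mathcal TU(t)|_{\sigma-\eta}\le\frac{C_0}\eta,\qquad|(\mathcal TU-\mathcal T\tilde U)(t)|_{\sigma-\eta}\le\frac{C_0}\eta\int_0^t|U-\tilde U|_\sigma\,dt'.\tag{5.4}$$
Moreover $\mathcal TU$ is continuous on $(0,t]$ for $|\cdot|_{\sigma-\eta}$.

Let $U_0=0$ and $U_{k+1}=\mathcal TU_k$. Choose $\lambda\ge\max(1,16C_0,8C_0/(r\sigma_0))$, and put
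$$d_k(\sigma,t)=\tfrac12\sigma_0(1+2^{-k})-\sigma-\lambda t,\qquad[U]_k=\sup_{\sigma,t>0,\ d_k>0}d_k^2\,|U(t)|_\sigma.$$
Then $[U]_{k+1}\le[U]_k$ and
$$\int_0^t|U|_\sigma\,dt'\le\frac{[U]_k}{\lambda d_k}.\tag{5.5}$$

We claim that $[U_{k+1}-U_k]_k\le C_04^{-k}$, and that $U_{k+1}$ is admissible wherever $d_{k+1}>0$. The first claim for $k=0$ follows from (5.4). Suppose it holds up to index $k$. Where $d_{k+1}>0$, we have $d_j\ge2^{-j-2}\sigma_0$ for $j\le k$. Hence
$$\int_0^t|U_{k+1}|_\sigma\,dt'\le\sum_{j\le k}\frac{C_04^{-j}2^{j+2}}{\lambda\sigma_0}\le r,$$
which is admissibility. Now apply (5.4) and (5.5) at radius $\sigma+\eta$, with $\eta=d_{k+1}/2$. This gives
$$[U_{k+2}-U_{k+1}]_{k+1}\le\frac{4C_0}\lambda[U_{k+1}-U_k]_k\le C_04^{-k-1},$$
and completes the induction.

The iterates converge to a fixed point on $\{\sigma+\lambda t<\sigma_0/2\}$. Let $\sigma_*=\sigma_0/8$ and $T\le\sigma_*/\lambda$. For $0<t\le T$ we obtain $\partial_tX=b$, $f=\mathcal F-\mathcal R$, and
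$$\|(v,w,b,\nabla b,f)\|_{\mathcal B,2\sigma_*}\le C,\qquad\|(\xi,\nabla\xi)\|_{\mathcal B,2\sigma_*}\le Ct.\tag{5.6}$$
By (2.5), these functions and their $Z$ derivatives satisfy the same bounds in $\mathcal M_{\sigma_*}$.

When $\nu=\delta=0$, we have $H=I$ and $\mathcal R=0$. The argument then uses only products, Lemma 3 and (2.5). It therefore also gives **(5.6) with $\mathcal S$ in place of $\mathcal B$**. We mark this solution by a superscript $0$.

### The fixed point solves (1.1)

Let
$$u=v\circ X^{-1},\qquad m=w\circ X^{-1},\qquad B=b\circ X^{-1}.$$
Then $u=\mathbb Pm$, and $B$ is Lipschitz. For a test field $\zeta$, formula (5.2) gives
$$\int m\cdot\zeta=\int u_{\rm in}\cdot(e^{\nu t\Delta}\zeta)(X)\,J+\int_0^t\!\!\int f(t')\cdot(e^{\nu(t-t')\Delta}\zeta)(X)\,J\,dt',$$
where $X$ and $J$ are taken at time $t$. In particular $m(t)\to u_{\rm in}$ weakly as $t\to0$.

Differentiate this identity in $t$. With $X$ frozen, the derivative is
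$$\nu\int m\cdot\Delta\zeta+\int f\cdot\zeta(X)J.$$
To compute the derivative through $X$, write the right-hand side as $\int w\cdot\zeta(X)J$. Since $\partial_t(\zeta_i(X)J)=\operatorname{div}(B\zeta_i)(X)\,J$, that derivative is
$$\int\mathcal R\cdot\zeta(X)J+\sum_i\int m_i\operatorname{div}(B\zeta_i).$$
As $f+\mathcal R=\mathcal F$, we obtain, in distributions,
$$\partial_tm+B\cdot\nabla m-\nu\Delta m=-(W\cdot\nabla v)\circ X^{-1}-(\nabla B)^T(m-u).$$

Integration by parts in the fields $Z$, together with Piola's identity, gives
$$(W\cdot\nabla v)\circ X^{-1}=\operatorname{div}(u\otimes u)-B\cdot\nabla u.\tag{5.7}$$
Since $m-u$ is a gradient,
$$B\cdot\nabla(m-u)+(\nabla B)^T(m-u)=\nabla\big(B\cdot(m-u)\big).$$
Therefore
$$\partial_tm+\operatorname{div}(u\otimes u)+\nabla\big(B\cdot(m-u)\big)=\nu\Delta m.$$
Applying $\mathbb P$ gives $\partial_tu+\mathbb P\operatorname{div}(u\otimes u)=\nu\Delta u$, with datum $u_{\rm in}$. Thus $u$ is the bounded mild solution if $\nu>0$, and a weak Euler solution if $\nu=0$.

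We record three consequences.

*Material surface.* By (5.1), the Lipschitz function $\tilde\rho=\rho\circ X^{-1}$ satisfies
$$|(\partial_t+u\cdot\nabla)\tilde\rho|\le C\tilde\rho^{\,2}.\tag{5.8}$$
So $X(t,\Gamma_0)$ moves with the fluid. It is a normal graph over $\Gamma_0$, because $\xi$ is parallel to $N$.

*Smoothing.* With $X=X(t)$, formula (5.2) reads
$$u(t)=e^{\nu t\Delta}\big[(\mathbb P_Xu_{\rm in})\circ X^{-1}\big]+\int_0^te^{\nu(t-t')\Delta}\big[(\mathbb P_Xf(t'))\circ X^{-1}\big]\,dt'.$$
The brackets are uniformly bounded, by Lemma 3. For $\nu>0$ it follows that
$$\|\nabla u(t)\|_\infty\le C(\nu t)^{-1/2},\qquad[\nabla u(t)]_{C^{1/2}}\le C(\nu t)^{-3/4}.\tag{5.9}$$

*Pressure.* The field $B\cdot\nabla u-u\cdot\nabla B+u\operatorname{div}B$ is the divergence of an antisymmetric matrix, so $\mathbb Q$ annihilates it. By (5.7),
$$P:=(\nabla\pi)\circ X=-\mathbb Q_X\big(W\cdot\nabla v+(\nabla b)Av-\operatorname{tr}((\nabla b)A)\,v\big).\tag{5.10}$$
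Thus $P$ is bounded in $\mathcal B_{3\sigma_*/2}$.

## 6. Proof of Theorem 1

### Part (a)

Put $\Gamma_t=X^0(t,\Gamma_0)$. The $\mathcal S$ bounds show that $u^0$ is $C^2$ up to $\Gamma_t$ from each side. The traces of $X^0_s$ and $v^0_s$ on $\Gamma_0$ are holomorphic in $s$, and the $Z_{ij}$ span the tangent spaces of $\Gamma_0$. Hence $\Gamma_t$ and $u^0_\pm$ are analytic, with a uniform radius. They are smooth in time, by repeated differentiation of $\partial_t(\xi^0,w^0)=(b^0,\mathcal F^0)$.

By (5.8), particles starting off the sheet never reach it. The vorticity equation therefore preserves irrotationality on each side. For a sheet with irrotational outer flow, the weak Euler equations are the Birkhoff–Rott system. In the periodic cases this includes a conserved constant drift. The analytic solution of that system is unique [SSBF]; see [EFM1, EFM2] for closed curves and surfaces. This proves (a).

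### Comparison in the moving coordinates

Fix $t_*\in(0,T]$ and let $\epsilon=\sqrt{\nu t_*+\delta^2}$. In this subsection, $\|\cdot\|_\sigma$ means $\|\cdot\|_{\mathcal W_\epsilon,\sigma}$. For $t\le t_*$ and $\sigma\le\sigma_*$, set
$$e(t,\sigma)=\|(b-b^0,\nabla(b-b^0),f-f^0)(t)\|_\sigma,\qquad\mathcal I(t,\sigma)=1+\int_0^te(t',\sigma)\,dt'.$$
By (2.3) and (5.6), $e\le C/\epsilon$. We will show that $e\le C$.

Clearly $\|(\xi-\xi^0,\nabla(\xi-\xi^0))\|_\sigma\le C\mathcal I$. With all heat operators evaluated at $X(t)$,
$$w-w^0=H_{\nu t}(u_{\rm in}-u_0)+(H_{\nu t}-I)u_0+\int_0^t\Big(H_{\nu(t-t')}(f-f^0)+(H_{\nu(t-t')}-I)f^0\Big)dt'.$$
The functions $u_0$ and $f^0$ are bounded in $\mathcal S_\sigma$. Lemma 4(b) gives first $\|u_{\rm in}-u_0\|_\sigma\le C$, and then $\|w-w^0\|_\sigma\le C\mathcal I$. Splitting $u_{\rm in}$ and $f$ in the same way in (5.3) gives $\|\mathcal R\|_\sigma\le C\mathcal I$.

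Next let $F\in\mathcal B_\sigma$, and let $F^0$ be bounded in $\mathcal B_{3\sigma_*/2}$. Subtracting the two versions of (3.1) gives
$$(I+\mathbb QL)(\Theta-\Theta^0)=\mathbb Q\big[JAF-J^0A^0F^0-(L-L^0)\Theta^0\big].$$
By (2.5), $F^0$ and $\Theta^0$ are bounded in $\mathcal M_{\sigma_*}$. Also $\|L\|_{\mathcal M,\sigma_*}\le CT$. For small $T$, Lemma 3 therefore yields
$$\|\mathbb Q_XF-\mathbb Q_{X^0}F^0\|_\sigma\le C\|F-F^0\|_\sigma+C\|\nabla(\xi-\xi^0)\|_\sigma.\tag{6.1}$$
In particular $\|v-v^0\|_\sigma\le C\mathcal I$.

For each term in Lemma 5, write
$$\Phi\psi-\Phi^0\psi^0=(\Phi-\Phi^0)\psi^0+\Phi(\psi-\psi^0).$$
After expanding $\Phi-\Phi^0$, each product contains exactly one difference, carrying at most one $Z$ derivative. All other factors are bounded in $\mathcal M_{\sigma_*}$. By (2.5),
$$e(t,\sigma-\eta)\le C_1\eta^{-1}\mathcal I(t,\sigma).$$

Let $d_*=\sigma_*-\sigma-8C_1t$, and let $S$ be the supremum of $d_*^2e$ over $d_*>0$, $t\le t_*$. It is finite. Applying the last inequality at radius $\sigma+\eta$, with $\eta=d_*/2$, gives $S\le2C_1+S/2$. Hence $S\le4C_1$.

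Decrease $T$ so that $8C_1T\le\sigma_*/4$. Then $e\le C$ at radius $\sigma_*/2$. Using also (5.10) and (6.1), we conclude that each of
$$\xi-\xi^0,\quad\nabla(\xi-\xi^0),\quad b-b^0,\quad\nabla(b-b^0),\quad v-v^0,\quad P-P^0$$
is bounded for $\|\cdot\|_{\sigma_*/4}$. Take $t=t_*$. By (2.3) and (2.5), each such difference $E$ satisfies
$$|E|+|ZE|\le C\big(\epsilon+e^{-\mathsf d/\epsilon}\big),\qquad\epsilon=\sqrt{\nu t+\delta^2}.\tag{6.2}$$

Suppose a Lipschitz function and its full gradient are both bounded by $C(\epsilon+e^{-\mathsf d/\epsilon})$. Then the function is $O(\epsilon)$ outside a fixed tube, and hence everywhere, by integration along normals. Put $\varpi=\pi\circ X$, so that $\nabla\varpi=G^TP$. This observation and (6.2) give
$$|X-X^0|+|Z(X-X^0)|+|b-b^0|+|Z(\varpi-\varpi^0)|\le C\epsilon.\tag{6.3}$$
Here $ZX$ and $Z\varpi$ are uniformly Lipschitz, because $Z\nabla X$ and $Z\nabla\varpi$ are bounded. Estimate (6.3) includes the assertion about $\Gamma_t^\nu$.

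### Parts (b) and (c)

Write a point as $z=X(t,x)=X^0(t,x')$. By (6.3), $|x-x'|\le C\epsilon$. We have
$$|u(z)-u^0(z)|\le|v(x)-v^0(x)|+|v^0(x)-v^0(x')|.$$
If $\mathsf d(x)>|x-x'|$, the last term is $O(\epsilon)$, since $v^0$ is piecewise Lipschitz. Otherwise it is at most $C\le C'e^{-\mathsf d(x)/\epsilon}$. Since $\operatorname{dist}(z,\Gamma_t)\le2\mathsf d(x)+C\epsilon$, estimate (6.2) proves (1.2).

Now let $\delta=0$. Where $\mathsf d\le\epsilon$, estimate (1.3) follows from (5.9). Elsewhere $|\rho|\ge c\epsilon$, and it follows from (6.2) and
$$|\nabla v|\le|\nabla v^0|+|\rho|^{-1}\sum_i|Z_i(v-v^0)|.$$

Integrating (1.2) gives the upper bound in (1.4). For the lower bound, take $T$ so small that $|u^0_+-u^0_-|\ge4c_0>0$ on the image in $\Gamma_t$ of a fixed open piece of $\Gamma_0$. Let $z$ lie in this image, and let $0<l<c_1\epsilon$ with $c_1$ small. The values of $u^0$ at $z\pm ln$ differ by at least $3c_0$. By (5.9), those of $u^\nu$ differ by at most $c_0$. So $|u^\nu-u^0|\ge c_0$ at one of the two points, and therefore on a set of measure at least $c\epsilon$. ∎

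**Remark.** For $\delta>0$, the proof of (b) uses only that $u_{\rm in}$ is solenoidal and that $\|u_{\rm in}-u_0\|_{\mathcal W_\delta,\sigma_0}$ is bounded. Thus (1.2) holds for all such initial layers.

## 7. Proof of Theorem 2

Let $\delta=0$. For a function $g$ near $\Gamma_0$, write $\hat g(a,y)=g(a,\rho=\sqrt\nu y)$. Let $\Gamma^\theta$ be the $\theta$-neighbourhood of $\Gamma_0$ in its complexification, and set
$$S_\theta=\Gamma^\theta\times\{y\ne0:\ |\arg y|<\theta\ \text{ or }\ |\arg(-y)|<\theta\}.$$

**Step 1: compactness.** Near a point of $\Gamma_0$, choose $i$ with $|N_i|\ge c$. On either side, use the coordinates $(a,\log|\rho|)$. In them, the $d$ fields $Z_{ij}$ ($j\ne i$) and $Z_i$ are uniformly analytic and uniformly independent, since $Z_{ij}\rho=0$ and $Z_i\log|\rho|=N_i$.

For this sequence of fields, $s\mapsto\phi_s(x)$ is therefore a holomorphic chart covering a ball of fixed radius in these coordinates. Consequently each $g\in L^\infty_{\sigma_*}$ extends holomorphically to $S_\theta\cap\{|\rho|<\theta\}$, with the same bound, for a fixed $\theta>0$.

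Off $\Gamma_0$, equation (1.1) reads
$$\partial_tv+W\cdot\nabla v+P=\sum_k(\sqrt\nu A^T\nabla)_k^2\,v,\qquad\partial_tJ+\operatorname{div}(JW)=0.\tag{7.1}$$
Since $\sqrt\nu\,\partial_i=y^{-1}Z_i$, the derivative $\partial_t\hat v$ is bounded on compact subsets of $S_\theta$. So is $\partial_t\hat G=\widehat{\nabla b}$. By the Montel and Arzelà–Ascoli theorems, every sequence $\nu\to0$ has a subsequence along which $\hat v$ and $\hat G$, and hence $\hat W$, converge locally uniformly on $[0,T]\times S_\theta$.

Let $\bar v$ and $h$ be the limits of $\hat v$ and $n\cdot\widehat{\partial_\rho X}$. They are bounded and holomorphic on $S_\theta$. By (5.6),
$$h=|N(a)|^{-1}+O(t),\tag{7.2}$$
where $|N(a)|$ is continued analytically.

**Step 2: the limit equations.** By (6.3) and Lipschitz continuity, the rescaled functions $\partial_\alpha X$, $b$ and $\partial_\alpha\varpi$ converge to $\partial_\alpha\gamma$, $\partial_t\gamma$ and $\partial_\alpha(\pi^0\circ\gamma)$.

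By (5.1), the $\partial_\rho$ component of $W$ disappears from the rescaled equations. Since $v=b+GW$, we get $\bar v=\partial_t\gamma+\bar v^\alpha\partial_\alpha\gamma$, where $\bar v^\alpha$ is the limit of $\hat W^\alpha$.

The vector $A^TN$ is orthogonal to every $\partial_\alpha X$, and $A^TN\cdot\partial_\rho X=1$. Hence $\sqrt\nu A^T\nabla\to h^{-1}n\,\partial_y$. If $\mu\,da$ is the area element of $\Gamma_t$, the Jacobian of $(a,\rho)\mapsto X$ tends to $\mu h$. Thus (7.1) gives, for $y\ne0$,
$$\big[\partial_t\bar v+\bar v^\alpha\partial_\alpha\bar v-(h^{-1}\partial_y)^2\bar v+\nabla_{\Gamma_t}\pi^0\big]_{\tan}=0,\qquad\partial_t(\mu h)+\partial_\alpha(\mu h\bar v^\alpha)=0.\tag{7.3}$$

Define $Y=\int_0^yh\,dy'$ and $V(t,a,Y)=\bar v(t,a,y)$. By (7.2),
$$\log(\pm Y)=\log(\pm y)-\log|N(a)|+O(t).$$
For small $T$, Rouché's theorem gives a holomorphic inverse on a fixed smaller domain $S_{\theta'}$. So $V$ is bounded and holomorphic there.

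Let $\omega=(\partial_t+\bar v^\alpha\partial_\alpha)Y$, computed at fixed $y$. In the variables $(t,a,Y)$, the transport operator becomes $\partial_t+V^\alpha\partial_\alpha+\omega\partial_Y$, and $h^{-1}\partial_y$ becomes $\partial_Y$. The second equation of (7.3) becomes
$$\partial_Y\omega=-\mu^{-1}\big(\partial_t\mu+\partial_\alpha(\mu V^\alpha)\big)=-\operatorname{div}_{\Gamma_t}V.$$
Since $\omega=0$ at $Y=0$, equation (1.5) holds for $Y\ne0$.

**Step 3: identification of the profile.** Let $V^\nu$ be the rescaled velocity in Theorem 2, and fix $(t,a,Y)$ with $Y\ne0$. Let $(a',\sqrt\nu y)$ be the preimage under $X$ of $\gamma^\nu(a)+\sqrt\nu Yn^\nu(a)$. The bi-Lipschitz bound gives $a'=a+O(\sqrt\nu)$ and $y=O(1)$. Moreover,
$$\sqrt\nu\,Yn^\nu(a)=\gamma^\nu(a')-\gamma^\nu(a)+\sqrt\nu\int_0^y\widehat{\partial_\rho X}(a',y')\,dy'.$$
Take the scalar product with $n^\nu(a)$. As $\gamma^\nu$ is bounded in $C^2$, we obtain $Y=\int_0^yh(a,y')\,dy'+o(1)$. Hence $V^\nu(t,a,Y)=\hat v(t,a',y)\to V(t,a,Y)$, locally uniformly for $Y\ne0$.

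By (5.9), $V^\nu$ is bounded in $C^{1,1/2}$ with respect to $Y$, locally uniformly for $t>0$. The convergence is therefore locally uniform across $Y=0$, and $V$ is $C^1$ in $Y$ there. It follows that (1.5) holds in distributions on the whole line. Estimates (1.2) and (6.3) give (1.6).

**Step 4: independence of the subsequence.** Since $V\cdot n=\partial_t\gamma\cdot n$ does not depend on $Y$, the normal component of the bracket in (1.5) equals
$$(\partial_t+V^\alpha\partial_\alpha)(\partial_t\gamma\cdot n)-V\cdot(\partial_t+V^\alpha\partial_\alpha)n.$$
This is a polynomial in $V$ with analytic coefficients. Thus $(\partial_t-\partial_Y^2)V=\mathcal N(V)$, where $\mathcal N$ is a polynomial, with coefficients analytic in $a$, in
$$V,\qquad\partial_\alpha V,\qquad Y\partial_YV,\qquad Y^{-1}\int_0^Y\operatorname{div}_{\Gamma_t}V\,dY'.$$

Let $V$ and $\tilde V$ be two subsequential limits, and write $\|\cdot\|_\theta$ for the supremum norm on $S_\theta$. For both limits, all the displayed quantities are bounded on $S_{\theta'/2}$. For $\theta\le\theta'/2$, Cauchy's inequality in $a$ and $\log(\pm Y)$ therefore gives
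$$\|\mathcal N(V)-\mathcal N(\tilde V)\|_{\theta-\eta}\le C\eta^{-1}\|V-\tilde V\|_\theta.$$

The semigroup $e^{t\partial_Y^2}$ is uniformly bounded for these norms. To see this, evaluate it at $e^{i\varphi}Y$ and rotate the line of integration by the same small angle $\varphi$. By (1.6), $V$ and $\tilde V$ have the same initial value. Duhamel's formula gives
$$\|(V-\tilde V)(t)\|_{\theta-\eta}\le\frac C\eta\int_0^t\|(V-\tilde V)(t')\|_\theta\,dt'.$$
Iterating $k$ times with $\eta=\theta'/(4k)$ yields
$$\|(V-\tilde V)(t)\|_{\theta'/4}\le C'(4eCt/\theta')^k.$$
Hence $V=\tilde V$ for $t<\theta'/(4eC)$, on all of $S_{\theta'}$ by analytic continuation. Repeating the argument covers $[0,T]$. The limit is thus independent of the subsequence, and the whole family converges. ∎
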